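\documentclass[reqno,oneside]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem*{ThmP}{Theorem 2$'$}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\ov}{\overline}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Clark measures and Chui's conjecture]{Clark measures and Chui's conjecture\\ for charges in the closed disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a polynomial of degree $N$ whose zeros lie in the closed unit disk. We prove that the area integral of $|P'/P|$ over the disk is smallest exactly when the zeros form a regular $N$-gon inscribed in the unit circle. For zeros on the circle this was conjectured by C.~K.~Chui in 1971. More generally, $z^N-M$ minimizes the integral among all monic polynomials of degree $N$ and Mahler measure $M$. When the zeros lie on the circle, the regular polygon also minimizes every subharmonic mean of $zP'/P$ on every smaller concentric circle.
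\end{abstract}

\maketitle

\section{Introduction}\label{s1}
Let $z_1,\dots,z_N$ be points of the complex plane, repetitions allowed, and let $P(z)=\prod_k(z-z_k)$. Up to complex conjugation, the logarithmic derivative $P'/P$ is the planar electrostatic field of unit charges placed at these points. Its total strength in the unit disk $\D$ is
$$
I(P)=\int_\D\left|\frac{P'}{P}\right|dA=\int_\D\Bigl|\sum_{k=1}^N\frac1{z-z_k}\Bigr|\,dA(z),
$$
where $dA$ is the area measure. If the charges lie on the unit circle $\T$, the field can be made arbitrarily small on any compact subset of $\D$ by taking $N$ large; see \cite{Kor} for the role of this effect in polynomial approximation. In 1971, C.~K.~Chui \cite{Chui} conjectured that for charges on $\T$ and for each $N$ the integral $I(P)$ is minimal when the charges are equally spaced.

D.~J.~Newman \cite{New} proved that $I(P)\ge\pi/18$ for charges on $\T$. E.~Abakumov, A.~Borichev, and K.~Fedorovskiy \cite{ABF} established the analogue of the conjecture for weighted $L^2$-norms under a concavity condition on the weight. E.~Doubtsov, A.~Tselishchev, and I.~Vasilyev \cite{DTV} extended Newman's estimate to unequal positive charges and to higher dimensions. They also discussed the problem in which unit charges may lie inside the disk.

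\medskip

We prove Chui's conjecture and show that nothing is gained by moving charges into the disk. The main result is the identity
\begin{equation}\label{main}
\min_{z_1,\dots,z_N\in\ov\D}I(P)=I(z^N-1).
\end{equation}
We know of no earlier proof of the conjecture. The argument for charges on $\T$ is short, however, and may have been noticed by others. It breaks down for interior charges, and most of the paper is devoted to them.

\subsection{Clark measures of finite Blaschke products}
Let $m$ be the normalized Lebesgue measure on $\T$, and write $\mean{u}_r=\int_\T u(r\xi)\,dm(\xi)$. Take a probability measure $\sigma$ on $\T$ with finite support. The formula
\begin{equation}\label{clark}
\frac1{1-\theta(z)}=\int_\T\frac{d\sigma(\xi)}{1-\bar\xi z},\qquad z\in\D,
\end{equation}
defines a finite Blaschke product $\theta$ with $\theta(0)=0$, whose degree is the number of atoms of $\sigma$. The measure $\sigma$ is called a Clark measure of $\theta$, after \cite{Cl}. By \eqref{clark},
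\begin{equation}\label{hs}
h_\sigma(z):=\int_\T\frac{z\,d\sigma(\xi)}{z-\xi}=\frac{\theta(z)}{\theta(z)-1}.
\end{equation}
If $\sigma=\frac1N\sum\delta_{z_k}$, then $h_\sigma=zP'/(NP)$. The uniform probability measure $\mu_N$ on the roots of unity of order $N$ corresponds to $\theta=z^N$.

\begin{Thm}\label{t1}
Let $\sigma$ be a probability measure supported on at most $N$ points of $\T$. For every subharmonic function $U\not\equiv-\infty$ on $\C$ and every $r\in(0,1)$ we have
\begin{equation}\label{e-t1}
\mean{U\circ h_\sigma}_r\ge\mean{U\circ h_{\mu_N}}_r.
\end{equation}
If equality holds for one function $U(\zeta)=|\zeta|^p$, $p>0$, and one radius $r$, then $\sigma$ is a rotation of $\mu_N$.
\end{Thm}

Chui's conjecture follows by taking $U(\zeta)=|\zeta|$ and integrating in $r$. For $U(\zeta)=|\zeta|^2$ and equal masses, the left hand side of \eqref{e-t1} is expressed through the pair energy of the Poisson kernel. In that case the inequality is an instance of the universal optimality of regular polygons, see H.~Cohn and A.~Kumar \cite{CK}.

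\subsection{The main result}
For charges inside the disk there is no comparison on individual circles. For example, $zP'/(NP)\equiv1$ when $P=z^N$, while $\mean{|h_{\mu_N}|}_r\to\infty$ as $r\to1$. The comparison of area integrals nevertheless remains true. Put $c_j=4^{-j}\binom{2j}{j}$.

\begin{Thm}\label{t2}
Let $P$ be a monic polynomial of degree $N\ge1$ with all zeros in $\ov\D$. Then
\begin{equation}\label{e-t2}
I(P)\ge I(z^N-1)=2\pi N\sum_{j=0}^\infty\frac{c_j^2}{(2j+1)N+1}.
\end{equation}
Equality holds if and only if $P=z^N-c$ with $|c|=1$.
\end{Thm}

We obtain this from a statement in which the zeros are unrestricted. Recall that the Mahler measure of $P=\prod(z-z_k)$ is $M(P)=\prod_k\max(1,|z_k|)$.

\begin{ThmP}
Let $P$ be a monic polynomial of degree $N\ge1$, and let $M=M(P)$. Then $I(P)\ge I(z^N-M)$. Equality holds if and only if $P=z^N-c$ with $|c|=M$.
\end{ThmP}

Our starting point is taken from R.~V.~Bessonov's paper \cite{Bes}. There a discrete measure is regarded as a Clark measure, and its Cauchy transform is estimated through the inner function in \eqref{clark} and by contour integration. We use this idea, though not the duality theorem proved with it. By \eqref{hs}, our problem becomes a comparison of $\theta$ with $z^N$. The values of $z^N$ on $r\T$ fill a circle, and so do those of $h_{\mu_N}$. A Cauchy integral over the latter circle splits $|\zeta|$ into two parts. One part is a logarithmic potential, whose mean is controlled by the degree. The other has a harmonic minorant that increases in the real direction, and its mean is controlled by reflecting the interior charges in $r\T$. The result is the estimate
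\begin{equation}\label{key0}
\mean{\left|\frac{zP'}{NP}\right|}_r\ge\Bigl(1-\frac nN\Bigr)\mean{\left|\frac{z}{z-1}\right|}_t+(\sqrt2-1)\frac nN\,t,
\end{equation}
where $n<N$ is the number of zeros in $r\D$ and $t=\prod_k\min(1,r/|z_k|)$. Its right hand side dominates an exact derivative in $r$, which gives Theorem~2$'$.

The remaining tools are classical. Reducing subharmonic means to Jensen's formula is a standard method of value distribution theory, see \cite{ESS}. The use of harmonic and subharmonic minorants for sharp inequalities goes back to \cite{Pic}. The function $\kappa$ in Section~\ref{s3} comes from the Schwarz function of a circle, as in the theory of quadrature domains \cite{Sha}.

\subsection{Weighted norms}
Theorem \ref{t1} solves the analogue of Chui's problem in every Bergman space with a radial weight. Compare \cite{ABF}, where $p=2$ and the weight is subject to a concavity condition.

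\begin{Cor}\label{c1}
Let $P$ be a monic polynomial of degree $N$ with all zeros on $\T$. For every $p>0$ and every nonzero positive Borel measure $\omega$ on $(0,1)$ we have
$$
\int\mean{\left|\frac{P'}{P}\right|^p}_r d\omega(r)\ge\int\mean{\left|\frac{Nz^{N-1}}{z^N-1}\right|^p}_r d\omega(r).
$$
If the right hand side is finite, equality holds only for $P=z^N-c$, $|c|=1$. Moreover, $\max_{|z|=r}|P'/P|\ge Nr^{N-1}/(1-r^N)$ for all $r\in(0,1)$.
\end{Cor}

For zeros in the closed disk, Theorem 2$'$ gives the following.

\begin{Cor}\label{c2}
Let $P$ be a monic polynomial of degree $N$ with all zeros in $\ov\D$, and let $v$ be a nonnegative nonincreasing function on $[0,1)$. Then
$$
\int_\D\left|\frac{P'}{P}\right|v(|z|)\,dA\ge\int_\D\left|\frac{Nz^{N-1}}{z^N-1}\right|v(|z|)\,dA.
$$
\end{Cor}

\section{Proof of Theorem \ref{t1}}\label{s2}

\subsection{Preliminaries}
In this section we consider rational functions
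\begin{equation}\label{h}
h(z)=\sum_{k=1}^N\frac{\alpha_k z}{z-z_k},\qquad \alpha_k\ge0,\quad\sum_{k=1}^N\alpha_k=1,
\end{equation}
where $z_k\in\C$. For $r>0$ put
\begin{equation}\label{t}
t(r)=\prod_{k=1}^N\frac{r}{\max(r,|z_k|)}.
\end{equation}
The model for $h$ is the M\"obius map $h_*(z)=z/(z-1)$. It is its own inverse and sends $\D$ onto the half-plane $\Re\zeta<1/2$. For $0<t<1$ it sends $t\D$ onto the disk
$$
\Delta_t=\{\zeta\in\C:\ |\zeta|<t|1-\zeta|\}.
$$
Since $h_*(z)-\zeta=((1-\zeta)z+\zeta)/(z-1)$, Jensen's formula gives
\begin{equation}\label{model}
\mean{\log|h_*-\zeta|}_t=\log\max\bigl(|\zeta|,\,t|1-\zeta|\bigr),\qquad\zeta\in\C.
\end{equation}

\begin{Lem}\label{l1}
Suppose that $|z_k|\ne r$ for all $k$, and let $t=t(r)$. Then
$$
\mean{\log|h-\zeta|}_r\ge\log\bigl(t|1-\zeta|\bigr),\qquad\zeta\in\C.
$$
\end{Lem}
\begin{proof}
We may assume that $\zeta\ne1$. Let $P=\prod(z-z_k)$. Then $Q=(h-\zeta)P$ is a polynomial of degree $N$ with leading coefficient $1-\zeta$. For every $a\in\C$ we have $\mean{\log|z-a|}_r=\log\max(r,|a|)$. Hence $\mean{\log|Q|}_r\ge\log(r^N|1-\zeta|)$ and $\mean{\log|P|}_r=\log(r^N/t)$. Subtract.
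\end{proof}

\begin{Lem}\label{l2}
Suppose that $|z_k|>r$ for all $k$, and let $t=t(r)$. For every subharmonic function $U\not\equiv-\infty$ on $\C$ we have
$$
\mean{U\circ h}_r\ge\mean{U\circ h_*}_t.
$$
If equality holds for $U(\zeta)=|\zeta|^p$ with some $p>0$, then the function $\theta=h/(h-1)$ satisfies $|\theta|=t$ on $r\T$.
\end{Lem}
\begin{proof}
Put $u(\zeta)=\mean{\log|h-\zeta|}_r$ and $u_*(\zeta)=\mean{\log|h_*-\zeta|}_t$. The function $h$ is analytic near $r\ov\D$ and vanishes at the origin, so $u(\zeta)\ge\log|\zeta|$. Together with Lemma~\ref{l1} and \eqref{model}, this shows that $u\ge u_*$ on $\C$.

Choose an open disk $B$ containing $h(r\ov\D)$ and $\ov{\Delta_t}$. By the Riesz decomposition theorem \cite[Section 3.7]{Ran},
$$
U(\eta)=H(\eta)+\int_B\log|\eta-\zeta|\,d\lambda(\zeta),\qquad\eta\in B,
$$
where $H$ is harmonic in $B$ and $\lambda$ is the restriction to $B$ of the Riesz measure of $U$. We have $\mean{H\circ h}_r=H(0)=\mean{H\circ h_*}_t$. The logarithm is bounded above on $B\times B$, so Fubini's theorem applies and yields
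$$
\mean{U\circ h}_r-\mean{U\circ h_*}_t=\int_B(u-u_*)\,d\lambda\ge0.
$$

For $U(\zeta)=|\zeta|^p$ we have $d\lambda=\frac{p^2}{2\pi}|\zeta|^{p-2}dA$. Thus equality forces $u=u_*$ almost everywhere in $B$. The functions $u$ and $u_*$ are the logarithmic potentials of the images of $m$ under the maps $\xi\mapsto h(r\xi)$ and $\xi\mapsto h_*(t\xi)$. Taking Laplacians, we see that these two measures coincide. Comparing their supports gives $h(r\T)=\partial\Delta_t$, so $|\theta|=t$ on $r\T$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
After adding points of zero mass if necessary, we can write $h_\sigma$ in the form \eqref{h} with all $z_k\in\T$. Then $t(r)=r^N$. Since $h_{\mu_N}(z)=h_*(z^N)$, inequality \eqref{e-t1} is contained in Lemma~\ref{l2}.

Suppose that equality holds for some $p$ and $r$. By Lemma \ref{l2}, the Blaschke product $\theta$ in \eqref{hs} has modulus $r^N$ on $r\T$. Let $a_1,\dots,a_d$ be its zeros, $d\le N$. Then
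$$
N\log r=\mean{\log|\theta|}_r=\sum_{j=1}^d\log\max(r,|a_j|)\ge d\log r\ge N\log r,
$$
so $|a_j|\le r$ for all $j$. It follows that $\log|\theta(z)|-N\log|z|$ is harmonic in the annulus $r<|z|<1$ and vanishes on its boundary. Hence $\theta=cz^N$ with $|c|=1$, and $\sigma$ is a rotation of $\mu_N$. \qed

\section{Proofs of Theorem \ref{t2} and Theorem 2$'$}\label{s3}
Throughout this section $\gamma=\sqrt2-1$. Applying Parseval's identity to $(1-z)^{-1/2}=\sum c_jz^j$, we get
\begin{equation}\label{Lambda}
\Lambda(t):=\mean{|h_*|}_t=\sum_{j=0}^\infty c_j^2t^{2j+1}=\frac{2t}{\pi}\int_0^{\pi/2}\frac{d\psi}{\sqrt{1-t^2\cos^2\psi}},\qquad0\le t<1.
\end{equation}
The last equality uses $\frac2\pi\int_0^{\pi/2}\cos^{2j}\psi\,d\psi=c_j$.

\subsection{Preliminaries}\label{s31}
Fix $t\in(0,1)$ and abbreviate $\Delta=\Delta_t$, $\Lambda=\Lambda(t)$. Put
$$
b=\frac{t^2}{1-t^2},\qquad g(\zeta)=\frac{\bar\zeta}{|\zeta|}.
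$$
The disk $\Delta$ has center $-b$ and radius $\sqrt{b(1+b)}$. It contains the segment $[-b,0]$, and its closure lies in the half-plane $\Re\zeta<1/2$. The equation of $\partial\Delta$ can be written as
\begin{equation}\label{schwarz}
\bar\zeta(\zeta+b)=b(1-\zeta).
\end{equation}
Let $E=[-b,0]\cup[1,\infty)$. Using principal branches, define the analytic function
$$
\kappa(\zeta)=\frac{\sqrt b\,(1-\zeta)^{1/2}}{\zeta\,(1+b/\zeta)^{1/2}},\qquad\zeta\in\C\setminus E.
$$
It is positive on $(0,1)$, and
\begin{equation}\label{ksq}
\kappa(\zeta)^2=\frac{b(1-\zeta)}{\zeta(\zeta+b)}.
\end{equation}
Finally, put
$$
\rho(x)=\frac1\pi\left|\frac{b(1-x)}{x(x+b)}\right|^{1/2},\qquad
\kappa_-(\zeta)=\int_{-b}^0\frac{\rho(x)\,dx}{\zeta-x},\qquad
\kappa_+(\zeta)=\int_1^\infty\frac{\rho(x)\,dx}{\zeta-x}.
$$

\begin{Lem}\label{l3}
The following assertions hold:
\begin{itemize}
\item[(a)] $\kappa=g$ on $\partial\Delta$, and $|\kappa|\le1$ on $\C\setminus(\Delta\cup E)$;
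\item[(b)] $\kappa=\kappa_-+\kappa_+$ on $\C\setminus E$;
\item[(c)] $\Lambda+\Re\kappa_+(\zeta)\ge\gamma t$ whenever $\Re\zeta\le1/2$;
\item[(d)] $\Re\kappa(\zeta)\le\Re g(\zeta)$ whenever $\Re\zeta=1/2$.
\end{itemize}
\end{Lem}
\begin{proof}
(a) By \eqref{schwarz} and \eqref{ksq}, on $\partial\Delta$ we have $\kappa^2=\bar\zeta/\zeta=g^2$. Both $\kappa$ and $g$ are continuous on $\partial\Delta$ and positive at the point where $\partial\Delta$ meets $(0,1)$. Hence $\kappa=g$ on $\partial\Delta$. The rational function $\kappa^2$ has no poles outside $\Delta$, vanishes at infinity, and is unimodular on $\partial\Delta$. The maximum principle gives $|\kappa|\le1$ outside $\Delta$.

(b) At the interior points of both components of $E$, the boundary values of $\kappa$ are $\kappa(x\pm i0)=\mp\pi i\rho(x)$. Moreover, $\kappa(\zeta)=O(|\zeta|^{-1/2})$ at infinity, and $\kappa(\zeta)=O(|\zeta-x_0|^{-1/2})$ near each of the points $x_0=-b,0,1$. Therefore Cauchy's formula in $\C\setminus E$ gives
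$$
\kappa(\zeta)=\frac1{2\pi i}\int_E\frac{\kappa(x+i0)-\kappa(x-i0)}{x-\zeta}\,dx=\int_E\frac{\rho(x)\,dx}{\zeta-x}.
$$

(c) Let $\zeta\uparrow1$ in (b). Since $\kappa(\zeta)\to0$, monotone convergence shows that
$$
\int_1^\infty\frac{\rho(x)\,dx}{x-1}=\int_{-b}^0\frac{\rho(x)\,dx}{1-x}=\frac{2\sqrt b}{\pi}\int_0^{\pi/2}\frac{d\psi}{\sqrt{1+b\sin^2\psi}}=\Lambda.
$$
Here we substituted $x=-b\sin^2\psi$ and used \eqref{Lambda}. Now let $\Re\zeta\le1/2$ and $x>1$. Then $\Re(x-\zeta)^{-1}\le(x-1/2)^{-1}$. Also,
$$
\frac{b}{x+b}=\frac{t^2}{(1-t^2)x+t^2}\ge\frac{t^2}{x},\qquad\text{whence}\qquad\rho(x)\ge\frac t\pi\cdot\frac{\sqrt{x-1}}{x}.
$$
Consequently,
\begin{align*}
\Lambda+\Re\kappa_+(\zeta)&\ge\int_1^\infty\Bigl(\frac1{x-1}-\frac1{x-1/2}\Bigr)\rho(x)\,dx
\ge\frac t\pi\int_1^\infty\frac{dx}{x(2x-1)\sqrt{x-1}}\\
&=\frac{2t}\pi\int_0^\infty\frac{dy}{(1+y^2)(1+2y^2)}=\gamma t.
\end{align*}

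(d) On the line $\Re\zeta=1/2$ we have $1-\zeta=\bar\zeta$, so $\kappa^2=g^2\,b/(\zeta+b)$. By continuity from the point $\zeta=1/2$,
$$
\kappa(\zeta)=|\kappa(\zeta)|\,e^{-i(\beta+\beta'/2)},\qquad\beta=\arg\zeta,\quad\beta'=\arg(\zeta+b).
$$
The angles $\beta$ and $\beta'$ lie in $(-\pi/2,\pi/2)$ and have the same sign. Thus $\cos(\beta+\beta'/2)\le\cos\beta$. Since $|\kappa(\zeta)|\le1$ and $\cos\beta>0$, we obtain $\Re\kappa(\zeta)\le\cos\beta=\Re g(\zeta)$.
\end{proof}

We now split the function $|\zeta|$. Define
\begin{gather}
L(\zeta)=\frac1{2\pi}\int_\Delta\log\Bigl|1-\frac\zeta\eta\Bigr|\,\frac{dA(\eta)}{|\eta|},\qquad
S(\zeta)=|\zeta|+\Lambda\Re\zeta-L(\zeta),\label{LS}\\
W(\zeta)=\Re\int_0^\zeta\bigl(\Lambda+\kappa_+(\eta)\bigr)\,d\eta,\qquad\zeta\in\C\setminus[1,\infty).\notag
\end{gather}
The density $1/|\eta|$ belongs to $L^{3/2}(\Delta)$ and is bounded away from the origin. Hence $L$ and $S$ are continuous on $\C$ and of class $C^1$ on $\C\setminus\{0\}$. The function $W$ is harmonic. All three functions vanish at the origin.

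\begin{Lem}\label{l4}
We have $S=W$ on $\ov\Delta$. If $\Re\zeta\le1/2$ and $s\ge0$, then
\begin{equation}\label{shift}
S(\zeta+s)\ge W(\zeta)+\gamma ts.
\end{equation}
\end{Lem}
\begin{proof}
For a real function $u$ of $\zeta=x+iy$ write $Du=u_x-iu_y$. The derivative of $u$ in the direction of a unit vector $e\in\C$ is then $\Re(e\,Du)$. We have $D|\zeta|=g$, $DW=\Lambda+\kappa_+$, and
$$
DL(\zeta)=\frac1{2\pi}\int_\Delta\frac{dA(\eta)}{(\zeta-\eta)|\eta|},\qquad\zeta\ne0.
$$
The function $g$ is bounded, and $\partial g/\partial\bar\eta=1/(2|\eta|)$ for $\eta\ne0$. Apply the Cauchy--Green formula to $g$ in $\Delta$ with a small disk around the origin removed, and let this disk shrink. For $\zeta\notin\partial\Delta\cup\{0\}$ we get
$$
g(\zeta)\chi_\Delta(\zeta)=\frac1{2\pi i}\oint_{\partial\Delta}\frac{g(\eta)\,d\eta}{\eta-\zeta}+DL(\zeta),
$$
where $\chi_\Delta$ is the indicator of $\Delta$. By Lemma \ref{l3}, $g=\kappa_-+\kappa_+$ on $\partial\Delta$. The function $\kappa_+$ is analytic near $\ov\Delta$, while $\kappa_-$ is analytic outside $[-b,0]$ and vanishes at infinity. So the contour term equals $\kappa_+(\zeta)$ in $\Delta$ and $-\kappa_-(\zeta)$ outside $\ov\Delta$. It follows that
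\begin{equation}\label{DS}
DS=\Lambda+\kappa_+\quad\text{in }\Delta\setminus\{0\},\qquad DS=g+\Lambda-\kappa_-\quad\text{outside }\ov\Delta.
\end{equation}
The first formula shows that $S=W$ on $\ov\Delta$.

By the second formula, $D(S-W)=g-\kappa$ outside $\ov\Delta\cup[1,\infty)$. The radial derivative of $S-W$ there is $1-\Re(\bar g\kappa)$, which is nonnegative by Lemma~\ref{l3}(a). Every ray from the origin leaves $\Delta$ exactly once. Integrating along such rays and recalling Lemma~\ref{l3}(c), we obtain
\begin{equation}\label{left}
S(\zeta)\ge W(\zeta),\qquad W_x(\zeta)\ge\gamma t\qquad\text{for }\Re\zeta\le1/2.
\end{equation}

In the half-plane $\Re\zeta\ge1/2$, formula \eqref{DS} gives $S_x=x/|\zeta|+\Lambda-\Re\kappa_-$. This function is bounded and continuous there. It is also superharmonic, because the Laplacian of $x/|\zeta|$ equals $-x/|\zeta|^3$. On the boundary line we have $S_x=W_x+\Re(g-\kappa)\ge\gamma t$, by \eqref{left} and Lemma~\ref{l3}(d). The minimum principle for bounded superharmonic functions in a half-plane now yields
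\begin{equation}\label{right}
S_x(\zeta)\ge\gamma t\qquad\text{for }\Re\zeta\ge1/2.
\end{equation}

If $\Re\zeta+s\le1/2$, then \eqref{shift} follows from \eqref{left}. Otherwise put $s_0=1/2-\Re\zeta$, so that $0\le s_0<s$. By \eqref{right} and \eqref{left},
$$
S(\zeta+s)\ge S(\zeta+s_0)+\gamma t(s-s_0)\ge W(\zeta)+\gamma ts. \qedhere
$$
\end{proof}

\subsection{An estimate on a single circle}
Let $P=\prod_{k=1}^N(z-z_k)$ and $h=zP'/(NP)$. This is a function of the form \eqref{h} with $\alpha_k=1/N$. Denote by $n(r)$ the number of indices $k$ with $|z_k|<r$. The next lemma contains estimate \eqref{key0}.

\begin{Lem}\label{l5}
Suppose that $|z_k|\ne r$ for all $k$. Put $\nu=n(r)/N$ and $t=t(r)$. If $\nu<1$, then $0<t<1$ and
\begin{equation}\label{key}
\mean{|h|}_r\ge(1-\nu)\Lambda(t)+\gamma\nu t.
\end{equation}
If $\nu=1$, then $t=1$ and $\mean{|h|}_r\ge1$.
\end{Lem}
\begin{proof}
The assertions about $t$ are clear from \eqref{t}. By the residue theorem, $\mean{h}_r=\nu$, which settles the case $\nu=1$. Let $\nu<1$, and take the functions $L$, $S$, $W$ constructed in Section~\ref{s31} for this value of $t$. By \eqref{LS},
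\begin{equation}\label{sum}
\mean{|h|}_r=\mean{L\circ h}_r+\mean{S\circ h}_r-\nu\Lambda(t).
\end{equation}

We first estimate the term with $L$. For $\eta\in\Delta$, Lemma \ref{l1} and formula \eqref{model} give
$$
\mean{\log|h-\eta|}_r\ge\log\bigl(t|1-\eta|\bigr)=\mean{\log|h_*-\eta|}_t.
$$
Subtract $\log|\eta|$ and integrate over $\Delta$ against $dA(\eta)/(2\pi|\eta|)$. This yields $\mean{L\circ h}_r\ge\mean{L\circ h_*}_t$. On $h_*(t\T)=\partial\Delta$ we have $L(\zeta)=|\zeta|+\Lambda(t)\Re\zeta-W(\zeta)$, by Lemma~\ref{l4}. The functions $\Re h_*$ and $W\circ h_*$ are harmonic near $t\ov\D$ and vanish at the origin, so their means are zero. Hence
\begin{equation}\label{estL}
\mean{L\circ h}_r\ge\mean{|h_*|}_t=\Lambda(t).
\end{equation}

To estimate the term with $S$, reflect the interior charges in the circle $r\T$. That is, put
$$
\tilde h(z)=\frac1N\sum_{|z_k|>r}h_*\Bigl(\frac z{z_k}\Bigr)+\frac1N\sum_{|z_k|<r}h_*\Bigl(\frac{\bar z_kz}{r^2}\Bigr).
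$$
This function is analytic near $r\ov\D$, vanishes at the origin, and satisfies $\Re\tilde h<1/2$ on $r\ov\D$. For $|z|=r$ and $|z_k|<r$ we have
$$
h_*\Bigl(\frac{\bar z_kz}{r^2}\Bigr)=1-\ov{\Bigl(\frac z{z-z_k}\Bigr)},\qquad
2\Re\frac z{z-z_k}-1=\frac{r^2-|z_k|^2}{|z-z_k|^2}.
$$
Therefore $h=\tilde h+q$ on $r\T$, where
$$
q(z)=\frac1N\sum_{|z_k|<r}\frac{r^2-|z_k|^2}{|z-z_k|^2}\ge0,\qquad\mean{q}_r=\nu.
$$
Apply \eqref{shift} with $\zeta=\tilde h(z)$ and $s=q(z)$, and average over $r\T$. Since $W\circ\tilde h$ is harmonic near $r\ov\D$ and vanishes at the origin, we obtain
\begin{equation}\label{estS}
\mean{S\circ h}_r\ge\mean{W\circ\tilde h}_r+\gamma t\nu=\gamma t\nu.
\end{equation}
Substituting \eqref{estL} and \eqref{estS} into \eqref{sum} gives \eqref{key}.
\end{proof}

\subsection{Proof of Theorem 2$'$}
Consider the increasing function
$$
G(t)=\int_0^1\Lambda(tr^N)\,dr=\sum_{j=0}^\infty\frac{c_j^2\,t^{2j+1}}{(2j+1)N+1},\qquad0\le t\le1.
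$$
Comparing coefficients, we see that
\begin{equation}\label{ode}
G(t)+NtG'(t)=\Lambda(t),\qquad0\le t<1.
\end{equation}

\begin{Lem}\label{l6}
The function $G$ is continuous on $[0,1]$, and $G(1)<1$. If $N\ge2$, then $G(t)<\gamma t$ for $0<t\le1$.
\end{Lem}
\begin{proof}
The sequence $(j+\frac14)c_j^2$ is increasing, because the ratio of consecutive terms is
$$
\frac{(4j+5)(2j+1)^2}{(4j+1)(2j+2)^2}=1+\frac1{(4j+1)(2j+2)^2}.
$$
By Wallis' formula its limit is $1/\pi$. Hence $c_j^2/(4j+3)\le1/(4\pi j(j+1))$ for $j\ge1$. Using this for $j\ge3$, we get
$$
\sum_{j=0}^\infty\frac{c_j^2}{4j+3}\le\frac13+\frac1{28}+\frac9{704}+\frac1{12\pi}<0.41<\gamma.
$$
If $N\ge2$, then $(2j+1)N+1\ge4j+3$, so $G(t)\le tG(1)<0.41\,t$. If $N=1$, then $(2j+1)N+1\ge(4j+3)/2$, so $G(1)<0.82$. In both cases the series for $G$ converges uniformly on $[0,1]$.
\end{proof}

Let $P$ be as in Theorem 2$'$ and $h=zP'/(NP)$. In polar coordinates,
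\begin{equation}\label{polar}
I(P)=2\pi N\int_0^1\mean{|h|}_r\,dr.
\end{equation}
For the polynomial $z^N-c$ with $|c|=M\ge1$ we have $h(z)=h_*(z^N/c)$. Thus
\begin{equation}\label{value}
I(z^N-c)=2\pi N\,G(1/M).
\end{equation}

Define $\Phi(r)=rG(t(r))$ for $0<r\le1$ and $\Phi(0)=0$. This function is continuous on $[0,1]$. Since $t(1)=1/M$, we have $\Phi(1)=G(1/M)$. The numbers $|z_k|$ divide $(0,1)$ into finitely many open intervals. On each of them $n(r)$ is a constant $n$, and $t(r)$ is a constant multiple of $r^{N-n}$. We compare $\mean{|h|}_r$ with $\Phi'(r)$ on such an interval, writing $\nu=n/N$ and $t=t(r)$.

If $n<N$, then \eqref{ode} gives
$$
\Phi'(r)=G(t)+(N-n)\,t\,G'(t)=(1-\nu)\Lambda(t)+\nu G(t).
$$
By Lemma \ref{l5},
$$
\mean{|h|}_r-\Phi'(r)\ge\nu\bigl(\gamma t-G(t)\bigr).
$$
The right hand side is zero for $n=0$. If $0<n<N$, then $N\ge2$, and it is positive by Lemma~\ref{l6}.

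If $n=N$, then $t\equiv1$ on the interval, and $\Phi'(r)=G(1)<1\le\mean{|h|}_r$ by the same two lemmas.

Thus $\mean{|h|}_r\ge\Phi'(r)\ge0$ on every interval, and the first inequality is strict wherever $n(r)>0$. Integrating, we obtain
$$
\int_0^1\mean{|h|}_r\,dr\ge\Phi(1)-\Phi(0)=G(1/M).
$$
By \eqref{polar} and \eqref{value}, this means that $I(P)\ge I(z^N-M)$.

Suppose now that equality holds. Then $n(r)=0$ for all $r<1$, so $P$ has no zeros in $\D$ and $t(r)=r^N/M$. Moreover, $\mean{|h|}_r=\Lambda(t(r))$ for almost all $r\in(0,1)$. The function $\theta=h/(h-1)$ is analytic in $\D$, because $\Re h<1/2$ there. By Lemma~\ref{l2} and continuity, $|\theta(z)|=|z|^N/M$ in $\D$. Hence $\theta=z^N/c$ with $|c|=M$. This gives $P'/P=Nz^{N-1}/(z^N-c)$, that is, $P=z^N-c$. The converse follows from \eqref{value}. \qed

\subsection{Proof of Theorem \ref{t2}}
A monic polynomial has all its zeros in $\ov\D$ if and only if its Mahler measure is $1$. Apply Theorem 2$'$ with $M=1$. The value of the minimum is given by \eqref{value}. \qed

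\section{Weighted norms and related estimates}\label{s4}

\subsection{Proof of Corollary \ref{c1}}
Let $\sigma=\frac1N\sum\delta_{z_k}$. On $r\T$ we have $|P'/P|=(N/r)|h_\sigma|$. Apply Theorem~\ref{t1} with $U(\zeta)=|\zeta|^p$, multiply by $(N/r)^p$, and integrate against $\omega$. If the two integrals are finite and equal, then equality holds in \eqref{e-t1} for at least one $r$, and $\sigma$ is a rotation of $\mu_N$. For the last assertion, take $p$-th roots in \eqref{e-t1} and let $p\to\infty$. \qed

\subsection{Proof of Corollary \ref{c2}}
Let $0<R\le1$. The monic polynomial $P_R(z)=R^{-N}P(Rz)$ has Mahler measure at most $R^{-N}$. Since $G$ is increasing, Theorem~2$'$ and \eqref{value} give
$$
\int_{R\D}\left|\frac{P'}{P}\right|dA=R\,I(P_R)\ge2\pi NR\,G(R^N)=\int_{R\D}\left|\frac{Nz^{N-1}}{z^N-1}\right|dA.
$$
For each $s>0$ the set $\{z\in\D:v(|z|)>s\}$ is, up to a set of zero area, either empty or a disk $R\D$. It remains to integrate in $s$. \qed

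\subsection{The best constant in Newman's inequality}
By \eqref{e-t2}, the sequence $I(z^N-1)$ is increasing. Polar coordinates centered at the point $1$ give
$$
I(z-1)=\int_{-\pi/2}^{\pi/2}2\cos\psi\,d\psi=4.
$$
So $I(P)\ge4$ for every nonconstant polynomial with zeros in $\ov\D$, and $4$ is the best constant that can replace $\pi/18$. As $N\to\infty$, the minimum in \eqref{main} tends to
$$
2\pi\sum_{j=0}^\infty\frac{c_j^2}{2j+1}=8\sum_{k=0}^\infty\frac{(-1)^k}{(2k+1)^2}=7.3277\ldots,
$$
by the classical evaluation of $\int_0^1K(t)\,dt$ as twice Catalan's constant, where $K$ is the complete elliptic integral of the first kind.

\subsection{Lengths of lemniscates}
Let $\ell_P(s)$ be the length of the part of the lemniscate $\{|P|=s\}$ lying in $\D$. The gradient of $\log|P|$ has modulus $|P'/P|$, so the coarea formula gives $I(P)=\int_0^\infty\ell_P(s)\,ds/s$. Theorem~\ref{t2} therefore has a geometric form: among monic polynomials of degree $N$ with zeros in $\ov\D$, the integral $\int_0^\infty\ell_P(s)\,ds/s$ is minimal precisely for the polynomials $z^N-c$ with $|c|=1$.

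\begin{thebibliography}{99}

\bibitem{ABF} E.~Abakumov, A.~Borichev, and K.~Fedorovskiy, \emph{Chui's conjecture in Bergman spaces}, Math. Ann. \textbf{379} (2021), 1507--1532.

\bibitem{Bes} R.~V.~Bessonov, \emph{Duality theorems for coinvariant subspaces of $H^1$}, Adv. Math. \textbf{271} (2015), 62--90.

\bibitem{Chui} C.~K.~Chui, \emph{A lower bound of fields due to unit point masses}, Amer. Math. Monthly \textbf{78} (1971), 779--780.

\bibitem{Cl} D.~N.~Clark, \emph{One dimensional perturbations of restricted shifts}, J. Analyse Math. \textbf{25} (1972), 169--191.

\bibitem{CK} H.~Cohn and A.~Kumar, \emph{Universally optimal distribution of points on spheres}, J. Amer. Math. Soc. \textbf{20} (2007), 99--148.

\bibitem{DTV} E.~Doubtsov, A.~Tselishchev, and I.~Vasilyev, \emph{Weighted Chui's conjecture}, preprint, 2026.

\bibitem{ESS} M.~Ess\'en, D.~F.~Shea, and C.~S.~Stanton, \emph{A value-distribution criterion for the class $L\log L$, and some related questions}, Ann. Inst. Fourier (Grenoble) \textbf{35} (1985), no.~4, 127--150.

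\bibitem{Kor} J.~Korevaar, \emph{Asymptotically neutral distributions of electrons and polynomial approximation}, Ann. of Math. (2) \textbf{80} (1964), 403--410.

\bibitem{New} D.~J.~Newman, \emph{A lower bound for an area integral}, Amer. Math. Monthly \textbf{79} (1972), 1015--1016.

\bibitem{Pic} S.~K.~Pichorides, \emph{On the best values of the constants in the theorems of M.~Riesz, Zygmund and Kolmogorov}, Studia Math. \textbf{44} (1972), 165--179.

\bibitem{Ran} T.~Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, Cambridge, 1995.

\bibitem{Sha} H.~S.~Shapiro, \emph{The Schwarz function and its generalization to higher dimensions}, Wiley, New York, 1992.

\end{thebibliography}

\end{document}
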